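\documentclass[10pt,a4paper,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\HH}{\mathrm{H}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}

\begin{document}
\title{Fake hypersurfaces over $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For all large $n$ and every $d\geq 3$, we construct a motive over $\Q$ with rational coefficients and good reduction everywhere which has the Hodge numbers of a smooth hypersurface of degree $d$ in $\PP^{n-1}$, and whose $L$-function satisfies the Hasse--Weil conjecture. This answers in large dimension a question of Chenevier. When $n$ is large with respect to $d$, the motive can be chosen so that its zeta function is that of an actual set of closed points of $\PP^{n-1}_\Z$. These results are unconditional. They show that neither the explicit formula nor the positivity of point counts can exclude smooth hypersurfaces over $\Z$ in large dimension.
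\end{abstract}

\section{Introduction}

\subsection{The questions}

Let $n,d\geq 3$. No hypersurface of degree $d$ in $\PP^{n-1}_\Z$ is known to be smooth over $\Z$. There is none for $n=3$, by Abrashkin and Fontaine \cite{Ab,Fo}. Following the method of Mestre \cite{Me}, Chenevier \cite{Ch} recently showed that the Hasse--Weil conjecture excludes all pairs with $n(d-2)/d\leq 555$. Apart from cubic surfaces, his proof sees the hypersurface only through the $L$-function of its middle cohomology.

He therefore asks whether there is a motive with good reduction everywhere and the Hodge numbers of a hypersurface, first with coefficients in $\overline{\Q}$, then with coefficients in $\Q$ and a pairing of the correct sign \cite[\S 1.4]{Ch}. He gives partial answers for $n$ odd, in terms of automorphic representations. For $n\geq 11139$, such a representation exists for all $d$, and one with rational Satake parameters exists for infinitely many $d$. The latter degrees are enormous: they are taken $\equiv 2$ modulo a multiple of $(n-1)!$. The rational question was left open in low degree, for instance for cubics, in all large dimensions.

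There is also a necessary condition which these questions do not record. For a pure motive $M$ of weight $w$ and a prime power $q=p^k$, let $a_q(M)$ be $q^{-w/2}$ times the trace of ${\rm Frob}_p^k$ on $M$. If $M$ is the primitive cohomology of a hypersurface $Z$ that is smooth over $\Z$, then $|Z(\F_q)|$ equals
\begin{equation}\label{eq:N}
N_q(M)=1+q+\dots+q^{n-2}+(-1)^n q^{(n-2)/2}a_q(M).
\end{equation}
As this number lies between $0$ and $|\PP^{n-1}(\F_q)|$, we must have
\begin{equation}\label{eq:small}
|a_q(M)|\leq q^{n/2}.
\end{equation}
The rank of $M$ is about $(d-1)^n/d$. So for each $q<(d-1)^2$, condition \eqref{eq:small} demands an exponentially strong cancellation among the Frobenius eigenvalues. Positivity of point counts is a powerful constraint on curves over finite fields \cite{DV}, and one could hope that, combined with the functional equation, it excludes smooth hypersurfaces over $\Z$ in every dimension. We show that it does not.

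\subsection{The main statements}

By a \emph{motive} we mean a pure Grothendieck motive over $\Q$ with coefficients in $\Q$, as in \cite{Sc}. It has \emph{level one} if each $\ell$-adic realization is unramified outside $\ell$ and crystalline at $\ell$, with Frobenius polynomials in $\Z[t]$ that are independent of $\ell$. We write $L(s,M)$ for its $L$-function, and $\Lambda(s,M)$ for the complete $L$-function normalized to have center $1/2$.

\begin{definition}\label{def:type}
A \emph{motive of type $(n,d)$} is an effective level one motive $M$ of weight $n-2$ such that:
\begin{itemize}
\item[(i)] $M$ has the Hodge numbers of the primitive middle cohomology of a smooth hypersurface of degree $d$ in $\PP^{n-1}(\C)$;
\item[(ii)] there is a nondegenerate $(-1)^n$-symmetric pairing $M\otimes M\to\Q(2-n)$;
\item[(iii)] $\Lambda(s,M)$ is entire, bounded in vertical strips, and $\Lambda(1-s,M)=\pm\Lambda(s,M)$.
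\end{itemize}
It is a \emph{fake hypersurface} if moreover there is a set $\Sigma$ of closed points of $\PP^{n-1}_\Z$, with residue fields $\kappa(x)$, such that
\begin{equation}\label{eq:zeta}
\prod_{x\in\Sigma}\frac{1}{1-|\kappa(x)|^{-s}}\;=\;\zeta(s)\,\zeta(s-1)\cdots\zeta(s-n+2)\;L(s,M)^{(-1)^n}.
\end{equation}
\end{definition}

The closed points of a hypersurface smooth over $\Z$ would satisfy \eqref{eq:zeta}. For $n$ even, the Hodge numbers of the full middle cohomology are obtained by adding $\Q(1-n/2)$ to $M$. The following theorem thus answers both of Chenevier's questions in large dimension, for either parity of $n$.

\begin{thmintro}\label{thm:A}
There is an integer $n_0$ such that a motive of type $(n,d)$ exists for all $n\geq n_0$ and all $d\geq 3$.
\end{thmintro}

Our main result is that the Frobenius traces can also be made far smaller than \eqref{eq:small} requires.

\begin{thmintro}\label{thm:B}
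Fix $d\geq 3$ and $0<\eta<1$. For all large $n$, there is a motive $M$ of type $(n,d)$ with $|a_q(M)|\leq q^{\eta n}$ for every prime power $q$. In particular, fake hypersurfaces of degree $d$ exist in all large dimensions.
\end{thmintro}

\subsection{Ideas of the proofs and organization of the paper}

We encode Hodge numbers in a Laurent polynomial $\HH(M)$. The polynomial $h$ of a hypersurface is studied in Sect.~\ref{sec:hodge}. Our motives are direct sums of tensor constructions on modular forms for ${\rm SL}_2(\Z)$, listed in Sect.~\ref{sec:blocks}. Their $L$-functions are controlled thanks to the work of Newton and Thorne \cite{NT}.

We first allow nonnegative \emph{real} multiplicities, which removes all divisibility conditions. In Sect.~\ref{sec:flat} we show that every sufficiently flat polynomial is then attained. The use of a matching argument for this purpose is borrowed from \cite[\S 7]{Ch}. In Sect.~\ref{sec:integral} we return to integral multiplicities, at a cost which is only polynomial in $n$. The point is that the three rational eigenforms of weights $12$, $16$ and $18$ already generate the whole lattice of Hodge polynomials. This proves Theorem~\ref{thm:A}.

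The main new ingredient is in Sect.~\ref{sec:traces}. We construct two effective classes $A$ and $A'$ whose Frobenius traces vanish at all small $q$, and such that $\HH(A')-\HH(A)=1$. Tensoring with $A$ or $A'$ kills the traces. Since $h$ varies slowly, it can be approximately divided by $\HH(A)+\HH(A')$, and the relation between $\HH(A)$ and $\HH(A')$ absorbs the error exactly. What remains has rank much smaller than $2^{\eta n}$. This is carried out in Sect.~\ref{sec:B}.

\subsection{What remains open}

We do not decide whether smooth hypersurfaces over $\Z$ exist, and there is no reason to think that our very reducible motives come from hypersurfaces. Theorem~\ref{thm:B} says that a proof of nonexistence, even for cubics, must use more than the properties in Definition~\ref{def:type}.

Unlike Theorem~\ref{thm:A}, it is not uniform in $d$. The next statement, proved in Sect.~\ref{sec:C}, explains why.

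\begin{thmintro}\label{thm:C}
Fix $n\geq 3$ and a finite set $\Pi$ of everywhere unramified unitary cuspidal automorphic representations of general linear groups over $\Q$. There are only finitely many $d$ for which a fake hypersurface of type $(n,d)$, or the primitive cohomology of a degree $d$ hypersurface of $\PP^{n-1}_\Z$ smooth over $\Z$, has a normalized $L$-function of the form $\prod_{\pi\in\Pi}L(s,\pi)^{m_\pi}$ with integers $m_\pi\geq 0$.
\end{thmintro}

Chenevier proved that only finitely many algebraic cuspidal representations of conductor one, of all ranks together, have their weights in $\{0,\dots,23\}$, and asked about larger weights \cite{HM}. A positive answer for $\{0,\dots,n-2\}$, together with the automorphy conjecture, would thus bound the degree of both true and fake hypersurfaces in $\PP^{n-1}_\Z$.

\section{The Hodge polynomial of a hypersurface}\label{sec:hodge}

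For a motive $M$ we set $\HH(M)=\sum h^{p,q}(M)\,u^{p-q}$. In what follows, a \emph{polynomial} is a real Laurent polynomial $g=\sum_i g(i)u^i$ with $g(i)=g(-i)$, whose exponents all have the same parity. Indices are understood to have that parity, and inequalities between polynomials are coefficientwise. We set
$$c_i=u^i+u^{-i},\qquad \textstyle\sum g=\sum_i g(i),\qquad \max g=\max_i g(i).$$
We denote by $\iota(g)$ the value of $g$ at $u=\sqrt{-1}$. The map $\iota$ is multiplicative. It vanishes for odd exponents, and $\iota(g)=\sum_i(-1)^{i/2}g(i)$ for even exponents.

Let $b_k$ be the coefficient of $t^k$ in $(1+t+\dots+t^{d-2})^n$. By Griffiths' formula (see \cite[\S 2.1]{Ch}), the polynomial $h$ of the primitive cohomology of a hypersurface is given by
\begin{equation}\label{eq:griffiths}
h(i)=b_{(n+i)d/2-n}\qquad (i\equiv n \bmod 2).
\end{equation}
Its sum is $\beta=\frac{d-1}{d}\big((d-1)^{n-1}+(-1)^n\big)\geq\frac12(d-1)^{n-1}$, so $\max h\geq \beta/n\geq 2^{n-2}/n$. Its degree $\tau$ satisfies $n/3-2\leq\tau\leq n-2$. A convolution of log-concave sequences without internal zeros is again such a sequence, so $(b_k)$ and $h$ are log-concave. In particular $h(i)$ is a nonincreasing function of $|i|$.

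\begin{lemma}\label{lem:uniform}
As $n\to\infty$, uniformly in $d\geq 3$, we have:
\begin{itemize}
\item[(i)] $\max h=o(\sum h)$, and $h(i)/h(j)\to1$ for bounded $i,j$;
\item[(ii)] $\iota(h)=o(\max h)$;
\item[(iii)] $h(i)\geq\binom{n}{30}$ for $|i|\leq\tau-20$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\max h=O(\beta/\sqrt n)$ by \cite[Lemma 4.6]{Ch}, a consequence of \cite{MR}. If $h(i)\leq(1-\epsilon)\max h$ for some bounded $i$ and some fixed $\epsilon>0$, log-concavity gives a geometric decay beyond $i$, hence $\beta=O(\max h)$. This proves (i).

For (ii) we may assume $n$ even. Set $F(t)=t+\dots+t^{d-1}$. Then $h(i)$ is the coefficient of $t^{(n+i)d/2}$ in $F^n$, so $\iota(h)=\pm\frac1d\sum_{\xi^d=-1}F(\xi)^n$. For such a $\xi$ we have
$$|F(\xi)|=\Big|\frac{1+\xi}{1-\xi}\Big|\leq\cot\frac{\pi}{2d}\leq\frac{2d}{\pi}\leq\frac3\pi(d-1).$$
Parseval's identity reads $\frac1d\sum_\xi|F(\xi)|^2=d-1$. So $|\iota(h)|\leq(3/\pi)^{n-2}(d-1)^{n-1}=o(\beta/n)$.

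For $0\leq i\leq\tau-20$ we have $h(-i)=b_k$ with $30\leq 10d\leq k\leq n(d-2)/2$. Hence $h(-i)\geq b_{30}\geq\binom n{30}$.
\end{proof}

\begin{lemma}\label{lem:regular}
Fix $d\geq3$, $0<\eta<1$ and $J\geq0$. Set $T=2^{\eta n/2}$, and let $L$ be the largest index with $h(L)\geq T$. As $n\to\infty$ we have $L\to\infty$. Uniformly for $|i|\leq L+J$, the ratio $r(i)=h(i+2)/h(i)$ stays in a compact subset of $]0,\infty[$, and $r(i+2)/r(i)\to1$.
\end{lemma}

\begin{proof}
The first assertion follows from Lemma~\ref{lem:uniform} (i). For $0<x<d-2$ set
$$\varphi(x)=\inf_{t>0}\big(\log(1+t+\dots+t^{d-2})-x\log t\big).$$
This function is smooth and tends to $0$ at both ends of the interval. We have $b_k\leq e^{n\varphi(k/n)}$. So for the indices $k$ corresponding to $|i|\leq L+J+4$ under \eqref{eq:griffiths}, the quotient $k/n$ stays in a compact subset of $]0,d-2[$.

The local limit theorem \cite[Ch. VII]{Pe}, applied to the law on $\{0,\dots,d-2\}$ proportional to $t^j$ with mean $x$, gives $\frac1n\log b_{\lfloor xn\rfloor}\to\varphi(x)$. The piecewise affine interpolations of $k/n\mapsto\frac1n\log b_k$ are concave and their limit is differentiable. Their slopes therefore converge to $\varphi'$, uniformly on compact sets. This gives $r(i)=\exp(d\,\varphi'(k/n)+o(1))$, and the lemma follows.
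\end{proof}

\section{A supply of level one motives}\label{sec:blocks}

\subsection{The blocks}

For $w$ odd, let $\delta_w$ be the dimension of the space of cusp forms of weight $w+1$ for ${\rm SL}_2(\Z)$. It vanishes exactly for $w$ in $W=\{1,3,5,7,9,13\}$. Deligne and Scholl \cite{De,Sc} attach to this space an effective level one motive $S_w$ of weight $w$, with $\HH(S_w)=\delta_wc_w$. It carries an alternating pairing for which the Hecke operators are selfadjoint. (It can also be cut out from the smooth proper stack $\overline{\mathcal M}_{1,w}$ over $\Z$, see \cite{CF}.) For $w=11,15,17,25$ we have $\delta_w=1$, and we write $\Delta_w$ for $S_w$.

A normalized eigenform $f$ of weight $w+1$, with Hecke field $E$, defines a summand of $S_w$ of rank $2$ over $E$. We denote by $\Sym^k[f]$ its $k$-th symmetric power over $E$, viewed as a motive with coefficients in $\Q$.

We shall use three kinds of motives, all called \emph{blocks}. The \emph{basic blocks} are the following, listed with their Hodge polynomials:
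$$\begin{array}{ll}
S_w\quad(w\notin W), & \delta_w\,c_w,\\[2pt]
\Sym^2\Delta_{25}\otimes S_w\quad(|w-50|\in W),\qquad & \delta_w\,(c_{w+50}+c_w+c_{w-50}),\\[2pt]
S_a\otimes S_b\quad(a>b\geq15), & \delta_a\delta_b\,(c_{a+b}+c_{a-b}),\\[2pt]
\Sym^2\Delta_{11}, & 1+c_{22},\\[2pt]
\Sym^4\Delta_{15}, & 1+c_{30}+c_{60}.
\end{array}$$
The \emph{twisted blocks} are the $\Sym^{2k}[f]\otimes B$, with $k\geq0$, $B$ basic, and $f$ of weight $>16$. The \emph{auxiliary blocks} are the $\Sym^a\Delta_v\otimes\Sym^b\Delta_w$, with $v\neq w$ in $\{11,15,17\}$ and $(a,b)\neq(0,0)$.

\begin{lemma}\label{lem:blocks}
If $B_1,\dots,B_r$ are blocks with $\sum_j\HH(B_j)=h$, then a direct sum of Tate twists of the $B_j$ is a motive $M$ of type $(n,d)$, and $a_q(M)=\sum_ja_q(B_j)$.
\end{lemma}

\begin{proof}
A block $B$ is effective of level one, and its weight $w$ is the degree of $\HH(B)$. It is built from the $S_v$ by tensor products, selfadjoint projectors and direct sums, so it has a nondegenerate $(-1)^w$-symmetric pairing. If $B$ is one of the $B_j$, then $w\leq n-2$ and $w\equiv n\bmod 2$. So $B((w-n+2)/2)$ is effective of weight $n-2$. Twisting changes none of $\HH$, $a_q$ and $\Lambda$. It remains to check condition (iii) of Definition~\ref{def:type} for each block.

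We use the following results. All symmetric powers of a level one eigenform are cuspidal automorphic \cite{NT}. The tensor products $\GL_2\times\GL_2$ and $\GL_2\times\GL_3$ are automorphic \cite{Ra,KS}. These lifts are compatible with the local parameters at all places. For everywhere unramified selfdual cuspidal $\pi,\pi'$, the function $\Lambda(s,\pi\times\pi')$ has the expected functional equation, and it is entire and bounded in vertical strips unless $\pi\simeq\pi'$ \cite{JPSS,MW,GS}.

This settles the auxiliary blocks, since $\Sym^a\Delta_v$ and $\Sym^b\Delta_w$ differ at infinity. It also shows that the $L$-function of a basic block is that of an isobaric sum of cuspidal representations $\pi$. These are unitary by Deligne's bound, and stable as a whole under duality. It then suffices to see that no such $\pi$ is isomorphic to a conjugate of $\Sym^{2k}f$, or to the trivial representation. For the first three types of basic blocks, the archimedean parameter is a sum of irreducible representations of dimension $2$, so $\pi$ has even rank. For the last two, $\pi$ is $\Sym^2\Delta_{11}$ or $\Sym^4\Delta_{15}$, which differs from $\Sym^{2k}f$ at infinity.
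\end{proof}

A \emph{class} is a formal real linear combination of motives, and it is \emph{effective} if its coefficients are $\geq0$. The maps $\HH$ and $a_q$ extend to classes, and are multiplicative for the tensor product. By Deligne's bound, an effective combination $x$ of blocks satisfies
\begin{equation}\label{eq:deligne}
|a_q(x)|\leq\textstyle\sum\HH(x).
\end{equation}

\subsection{The lattice generated by the auxiliary blocks}

\begin{lemma}\label{lem:lattice}
Every polynomial with integer coefficients is an integral linear combination of Hodge polynomials of auxiliary blocks.
\end{lemma}

\begin{proof}
We work modulo the group $\mathcal L$ of such combinations. For $a\geq1$ we have $c_{av}=\HH(\Sym^a\Delta_v)-\HH(\Sym^{a-2}\Delta_v)$, with $\Sym^{-1}=0$. So for $a,b\geq3$ the product
\begin{equation}\label{eq:product}
c_{av}\,c_{bw}=c_{av+bw}+c_{av-bw}
\end{equation}
lies in $\mathcal L$. Any $i\in\Z$ may be written $av-bw$ with $a\geq3$ and $b\geq v+3$. Comparing \eqref{eq:product} for $(a,b)$ and $(a+w,b-v)$ gives $c_i\equiv c_{i+2vw}$. The three periods $330$, $374$ and $510$ have greatest common divisor $2$. So each $c_i$ is congruent to $c_{33}$ or $c_{44}$, and both lie in $\mathcal L$. Finally $1=\HH(\Sym^2\Delta_{11})-c_{22}\in\mathcal L$.
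\end{proof}

Each integer $i\geq140$ is uniquely $11a+15b$ with $0\leq a\leq14$ and $b\geq0$. Set $U_i=\Sym^a\Delta_{11}\otimes\Sym^b\Delta_{15}$. The polynomial $\HH(U_i)$ has degree $i$, and its coefficients are $0$ or $1$ because $a\leq 14$.

By Lemma~\ref{lem:lattice}, we may fix a finite set $\mathcal U$ of auxiliary blocks, containing all those of weight $<140$, whose Hodge polynomials generate a group containing $1$ and the $c_i$ with $0\leq i<140$.

\begin{lemma}\label{lem:size}
Each $c_i$, $i\geq0$, is an integral combination of the $\HH(U)$, with $U$ in $\mathcal U\cup\{U_j:140\leq j\leq i\}$, whose coefficients have absolute values of sum at most $4i+O(1)$.
\end{lemma}

\begin{proof}
Let $i=11a+15b\geq140$ as above. If $ab=0$, then $c_i$ is a difference of two such $\HH(U)$. Otherwise, by \eqref{eq:product}, $c_i+c_{|11a-15b|}$ is a signed sum of at most four of them. We conclude by induction.
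\end{proof}

\section{Flat polynomials}\label{sec:flat}

\begin{definition}
A polynomial $g\geq0$ is \emph{flat} if it satisfies
\begin{itemize}
\item[(F1)] $g(i)\geq\frac34g(j)$ for all $|i|,|j|\leq120$,
\item[(F2)] $\sum g\geq200\max g$,
\item[(F3)] $|\iota(g)|\leq\frac12g(0)$ in the case of even exponents.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:cone}
A flat polynomial is the Hodge polynomial of an effective combination of basic blocks.
\end{prop}

\begin{proof}
Assume first that the exponents are odd. For each $j\in W$ and each $w=50\pm j$, take $\Sym^2\Delta_{25}\otimes S_w$ with coefficient $g(j)/(2\delta_w)$. This accounts exactly for $g(j)$. It also uses $g(j)/2$ at each of the indices $50\pm j$ and $100\pm j$. These $24$ indices are distinct and at most $113$, so the remainder is $\geq0$ by (F1). It vanishes on $W$, so it is attained by the $S_w$.

Assume now that the exponents are even. Subtract $x(1+c_{22})+y(1+c_{30}+c_{60})$ from $g$, where $x+y=g(0)$ and $y-x=\iota(g)$. By (F3) we have $0\leq x,y\leq\frac34g(0)$. So the remainder $g_1$ is $\geq0$ by (F1), and it satisfies $g_1(0)=\iota(g_1)=0$.

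Let $I_0$ and $I_2$ be the sets of positive integers congruent to $0$ and $2$ modulo $4$. As $\iota(g_1)=0$, they have the same mass for $g_1$, namely
$$\mu=\tfrac14\textstyle\sum g_1\geq\frac14(\sum g-5\max g)\geq30\max g.$$
Join $i\in I_0$ to $j\in I_2$ when $|i-j|\geq30$. Then $c_i+c_j$ is a positive multiple of $\HH(S_a\otimes S_b)$, with $a=(i+j)/2$ and $b=|i-j|/2$. It thus suffices to transport the mass of $I_0$ onto that of $I_2$ along the edges of this graph.

By the weighted form of Hall's theorem \cite{Ga}, this is possible provided $g_1(I)+g_1(J)\leq\mu$ whenever $I\subset I_0$ and $J\subset I_2$ are joined by no edge. This is clear if $I$ or $J$ is empty. Otherwise each of them has at most $15$ elements, so $g_1(I)+g_1(J)\leq30\max g$.
\end{proof}

\section{Integral multiplicities and proof of Theorem~\ref{thm:A}}\label{sec:integral}

\begin{prop}\label{prop:round}
For all large $n$, independently of $d$, there is a polynomial $g\geq 0$ with $0\leq h(i)-g(i)\leq3n^{12}$ for all $i$, which has the following property. Let $x$ be an effective combination of blocks with $\HH(x)=g$, and assume that the ranks of the distinct blocks occurring in $x$ have sum at most $n^5$. Then there is a motive $M$ of type $(n,d)$ with $|a_q(M)-a_q(x)|\leq n^{14}$ for all $q$.
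\end{prop}

\begin{proof}
We first remove the extreme Hodge numbers, which may be small. Let $m$ be the largest index with $h(m)\geq n^{12}$. By Lemma~\ref{lem:uniform} (iii) we have $m\geq\tau-20$. For $m\leq i<\tau$, log-concavity gives
$$\frac{h(i)}{h(i+2)}\geq\Big(\frac{h(m-20)}{h(m+2)}\Big)^{1/11}\geq\Big(n^{-12}\binom n{30}\Big)^{1/11}\geq n.$$
So $\sum_{j>i}h(j)\leq2h(i+2)\leq2h(i)/n$ for all $i\geq m$. By descending induction on $j$, there are therefore integers $0\leq k_j\leq h(j)$, for $m<j\leq\tau$, such that $p=\sum_jk_j\HH(U_j)$ agrees with $h$ at all $|i|>m$. The coefficients of $p$ are at most $\min(2n^{12},\,2h(m)/n)$.

We next set aside a reserve. Let $\mathcal V$ be the set of blocks in $\mathcal U\cup\{U_j:140\leq j\leq m\}$ whose weight has the parity of $n$. Set $\rho=n^8\sum_{U\in\mathcal V}\HH(U)$. For $n$ large, $\rho$ has degree $m$ and coefficients at most $n^9$. The polynomial $g=h-p-\rho$ then has integer coefficients and degree at most $m$, and it satisfies the required inequalities.

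Now let $x$ be as in the statement, and let $\lfloor x\rfloor$ be obtained by rounding its coefficients down. The polynomial $e=g-\HH(\lfloor x\rfloor)$ has nonnegative integer coefficients, degree at most $m$, and $\sum e\leq n^5$. By Lemma~\ref{lem:size}, it is an integral combination of the $\HH(U)$, $U\in\mathcal V$, with coefficients of absolute value at most $n^8$. So $e+\rho$ is a sum of Hodge polynomials of blocks.

We may thus apply Lemma~\ref{lem:blocks} to $h=\HH(\lfloor x\rfloor)+(e+\rho)+p$. By \eqref{eq:deligne}, the resulting motive satisfies $|a_q(M)-a_q(x)|\leq2\sum e+\sum(h-g)\leq n^{14}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
As $\max h$ grows exponentially, assertions (i) and (ii) of Lemma~\ref{lem:uniform} also hold for $g$. So $g$ is flat for $n$ large, uniformly in $d$. Proposition~\ref{prop:cone} provides $x$ with $\HH(x)=g$. There are $O(n^2)$ basic blocks of weight at most $n$, each of rank $O(n^2)$, so Proposition~\ref{prop:round} applies.
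\end{proof}

\section{Two effective classes without traces}\label{sec:traces}

\begin{prop}\label{prop:A}
For any $Q$, there are eigenforms $f,f'$ of weight $>16$, and effective combinations $A,A'$ of the $\Sym^{2k}[f]$ and the $\Sym^{2k}[f']$, such that
$$\HH(A')=\HH(A)+1\qquad\text{and}\qquad a_q(A)=a_q(A')=0\quad\text{for all }q\leq Q.$$
\end{prop}

Let $f$ be an eigenform of weight $w+1$, with Hecke field $E$. Write its $p$-th coefficient as $2p^{w/2}\cos\theta_p(f)$, and set $\theta_q(f)=k\theta_p(f)$ for $q=p^k$. Let $\Theta(f)$ be the finite set of the $\theta_q(f^\sigma)$, where $q\leq Q$ and $f^\sigma$ runs over the Galois conjugates of $f$.

\begin{lemma}\label{lem:generic}
There are eigenforms $f$ and $f'$, of weights $w+1>16$ and $w'+1>16$, such that $\Theta(f)$ and $\Theta(f')$ do not meet $\pi\Z$, and such that the sets
$$X=\{\cos2w'\theta:\theta\in\Theta(f)\}\qquad\text{and}\qquad X'=\{\cos2w\theta:\theta\in\Theta(f')\}$$
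are disjoint.
\end{lemma}

\begin{proof}
Fix $p$. As the weight tends to infinity, the $\theta_p(f)$ become equidistributed for a measure without atoms \cite{Se,CDF}. So the proportion of eigenforms for which $\theta_p(f)$ takes a given value tends to $0$, uniformly in that value.

We may thus choose $f$ with $\cos2\theta_q(f)\neq1$ for all $q\leq Q$. Having fixed $f$, the conditions $\cos2\theta_q(f')\neq1$ and $\cos2w\theta_q(f')\notin X$, for $q\leq Q$, exclude finitely many values of each $\theta_p(f')$ with $p\leq Q$. These values depend on $w'$, but their number is bounded independently of $w'$. So the conditions hold for some $f'$ when $w'$ is large.

Finally, for any integer $j$, the number $\cos2j\theta_p$ is a rational polynomial in the $p$-th coefficient of the form. So $X$ is Galois stable, and the conditions pass to the conjugates of $f$ and $f'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
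Set $\chi_k(\theta)=\sin((k+1)\theta)/\sin\theta$. The $\chi_{2k}$ form a basis of the real polynomials in $\cos2\theta$. For $R=\sum_k r_k\chi_{2k}$, define the class
$$R[f]=\frac1{[E:\Q]}\sum_kr_k\,\Sym^{2k}[f].$$
Then $a_q(R[f])$ is the average of the $R(\theta_q(f^\sigma))$, and $\HH(R[f])$ is obtained from $R$ by substituting $u^w$ for $e^{\sqrt{-1}\theta}$.

Take $f,f'$ as in Lemma~\ref{lem:generic}. By interpolation, there is a real polynomial $\Phi$ equal to $1$ on $X$ and to $0$ on $X'$. Set
$$R(\theta)=1-\Phi(\cos2w'\theta),\qquad R'(\theta)=\Phi(\cos2w\theta),\qquad D=R[f]+R'[f'].$$
The function $R$ vanishes on $\Theta(f)$ and $R'$ vanishes on $\Theta(f')$, so $a_q(D)=0$ for $q\leq Q$. Moreover
$$\HH(D)=1-\Phi(\tfrac12c_{2ww'})+\Phi(\tfrac12c_{2ww'})=1.$$

It remains to dominate $D$ by an effective class without traces. For $\theta\notin\pi\Z$ there is an integer $k(\theta)$ with $\chi_{2k(\theta)}(\theta)<0$. Indeed, by symmetry we may assume $0<\theta\leq\pi/2$, and then some odd multiple of $\theta$ lies in $]\pi,2\pi[$. Let $K$ bound the indices $k$ occurring in $R$ and $R'$, and set
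$$Y=(\chi_0+\chi_2+\dots+\chi_{2K})\prod_{\theta\in\Theta(f)}\big(\chi_{2k(\theta)}-\chi_{2k(\theta)}(\theta)\big).$$
This function vanishes on $\Theta(f)$. By the Clebsch--Gordan rule its coefficients on the $\chi_{2k}$ are $\geq0$, and they are $>0$ for $k\leq K$. Define $Y'$ in the same way from $f'$. For $\lambda$ large, the classes $A=\lambda(Y[f]+Y'[f'])$ and $A'=A+D$ have the required properties.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:B}

We fix $d$ and $\eta$, and take $A,A'$ from Proposition~\ref{prop:A} with $Q=d^{1/\eta}$. These classes do not depend on $n$. We let $n\to\infty$, with $T$ and $L$ as in Lemma~\ref{lem:regular}, and $g$ as in Proposition~\ref{prop:round}. Implied constants may depend on $d$ and $\eta$.

\subsection{Dividing the Hodge polynomial}

\begin{lemma}\label{lem:divide}
For $n$ large, there are flat polynomials $\alpha,\alpha',\gamma$ with
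$$g=\HH(A)\,\alpha+\HH(A')\,\alpha'+\gamma\qquad\text{and}\qquad\max\gamma=O(T).$$
\end{lemma}

\begin{proof}
Set $P=\HH(A)+\HH(A')$, of degree $J$ say. It has even exponents, nonnegative coefficients, and constant coefficient at least $1$. By Lemma~\ref{lem:regular}, there is a constant $0<c\leq1$ such that, uniformly for $|i|\leq L+2J$, the ratio $\psi(i)=h(i)/(Ph)(i)$ satisfies
\begin{equation}\label{eq:psi}
c\leq\psi(i)\leq1\qquad\text{and}\qquad\psi(i+2)-\psi(i)=o(1).
\end{equation}
In this range $h(i)$ is at least a constant times $T$, so $g(i)=(1+o(1))h(i)$. Set $\epsilon=c/100$.

\smallskip\noindent\emph{An approximate quotient.} Define $\alpha_1(i)=(1-\epsilon)\psi(i)h(i)$ for $|i|\leq L$, and $\alpha_1(i)=0$ otherwise. By \eqref{eq:psi}, the unimodality of $h$ and Lemma~\ref{lem:uniform} (i), we have
$$|\iota(\alpha_1)|\leq\sum_i|\alpha_1(i+2)-\alpha_1(i)|=O(\max h)+o(\textstyle\sum h)=o(\sum\alpha_1).$$
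For $n$ odd, set $\alpha_0=\alpha_1$. For $n$ even, set $\alpha_0(i)=(1-\kappa(-1)^{i/2})\alpha_1(i)$, with $\kappa=\iota(\alpha_1)/\sum\alpha_1=o(1)$. In both cases $\iota(\alpha_0)=0$ and $\alpha_0(i)=(1+o(1))\alpha_1(i)$.

By \eqref{eq:psi}, for $|i|\leq L+J$ we have
$$(P\alpha_0)(i)\leq(1-\epsilon+o(1))\,\psi(i)\,(Ph)(i)=(1-\epsilon+o(1))\,h(i),$$
with equality for $|i|\leq L-J$. For $|i|>L+J$ the left-hand side vanishes. So $e=g-P\alpha_0$ satisfies $0\leq e\leq h$. Moreover $e(i)=(\epsilon+o(1))h(i)$ for $|i|\leq L-J$, and $e(i)=g(i)$ for $|i|>L+J$.

\smallskip\noindent\emph{The remainder.} Set $\gamma(i)=e(i)$ for $|i|>L-J$. These coefficients are $O(T)$ by Lemma~\ref{lem:regular}. For $|i|\leq L-J$, set $\gamma(i)=\epsilon T$ if $n$ is odd. If $n$ is even, set instead $\gamma(i)=\epsilon T(1+\kappa'(-1)^{i/2})$, where $\kappa'$ is chosen so that $\iota(\gamma)=0$.

We claim that $\kappa'=O(1/L)$. Indeed, the indices $|i|>L+J$ contribute $O(T)$ to $\iota(\gamma)$, because $h$ is monotone on each side and $\sum(h-g)=O(n^{13})$. The boundedly many indices with $L-J<|i|\leq L+J$ contribute $O(T)$ as well, and so does the constant part $\epsilon T$ of the remaining ones. This proves the claim. As $L\to\infty$, the polynomial $\gamma$ is flat for $n$ large, and $\max\gamma=O(T)$.

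\smallskip\noindent\emph{Absorbing the error.} The polynomial $e_1=e-\gamma$ is supported in $|i|\leq L-J$. There, $e(i)$ and $\gamma(i)$ both lie in $[0,2\epsilon h(i)]$, so $|e_1(i)|\leq0.03\,\alpha_0(i)$ for $n$ large. Set $\alpha=\alpha_0-e_1$ and $\alpha'=\alpha_0+e_1$. As $\HH(A')-\HH(A)=1$, we get
$$\HH(A)\,\alpha+\HH(A')\,\alpha'=P\alpha_0+e_1=g-\gamma.$$
The polynomials $\alpha$ and $\alpha'$ lie between $0.97\,\alpha_0$ and $1.03\,\alpha_0$. They therefore satisfy (F1) and (F2), by \eqref{eq:psi} and Lemma~\ref{lem:uniform} (i). Finally $\iota(\alpha')=-\iota(\alpha)=\iota(g)=o(\max h)$ by Lemma~\ref{lem:uniform} (ii), which gives (F3).
\end{proof}

\subsection{The bound on the traces}

By Proposition~\ref{prop:cone}, the polynomials $\alpha,\alpha',\gamma$ are the Hodge polynomials of effective combinations $y,y',z$ of basic blocks. The class
$$x=A\otimes y+A'\otimes y'+z$$
is an effective combination of $O(n^2)$ blocks, each of rank $O(n^2)$, and $\HH(x)=g$. Let $M$ be the motive of type $(n,d)$ given by Proposition~\ref{prop:round}.

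For $q\leq Q$ we have $a_q(x)=a_q(z)$. By \eqref{eq:deligne}, for $n$ large,
$$|a_q(M)|\leq\textstyle\sum\gamma+n^{14}=O(n\,2^{\eta n/2})\leq q^{\eta n}.$$
For $q>Q$ we simply have $|a_q(M)|\leq\beta\leq d^n\leq q^{\eta n}$. This proves the first assertion of Theorem~\ref{thm:B}.

\subsection{The set of closed points}

Take $\eta=1/4$ and $n\geq12$. The last term of \eqref{eq:N} is then at most $q^{n-2}/4$ in absolute value. Fix a prime $p$. The series $\exp(\sum_kN_{p^k}(M)t^k/k)$ lies in $1+t\Z[[t]]$, since the Frobenius polynomial of $M$ has integer coefficients. So it equals $\prod_k(1-t^k)^{-\nu_{p,k}}$ for integers $\nu_{p,k}$, which are given by M\"obius inversion:
$$k\,\nu_{p,k}=\sum_{j\mid k}\mu(k/j)\,N_{p^j}(M).$$
We have $\frac34q^{n-2}\leq N_q(M)\leq\frac94q^{n-2}$ for all $q$. With $q=p^k$ this gives
$$k\,\nu_{p,k}\geq\tfrac34q^{n-2}-\tfrac92q^{(n-2)/2}>0.$$
The numbers $|\PP^{n-1}(\F_q)|-N_q(M)$ satisfy the same bounds with $n-1$ in place of $n-2$. The same computation then shows that $\nu_{p,k}$ is less than the number of closed points of degree $k$ of $\PP^{n-1}_{\F_p}$.

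Choose $\nu_{p,k}$ such points for each $p$ and $k$, and let $\Sigma$ be the set of all of them. Then \eqref{eq:zeta} holds Euler factor by Euler factor, so $M$ is a fake hypersurface. \qed

\section{Proof of Theorem~\ref{thm:C}}\label{sec:C}

For $\pi\in\Pi$ and $q=p^k$, let $a_q(\pi)$ be the trace of the $k$-th power of the Satake parameter of $\pi_p$. The functions $q\mapsto a_q(\pi)$ are linearly independent. Indeed, the series
$$\sum_{q=p^k}a_q(\pi)\overline{a_q(\pi')}\,\frac{\log p}{q^s}=-\frac{L'}{L}(s,\pi\times\pi'^\vee)$$
continues to a function with residue $1$ at $s=1$ if $\pi\simeq\pi'$, and residue $0$ otherwise \cite{JS,Sh}.

There is therefore a finite set of prime powers on which these functions remain independent. For $M$ as in the statement we have $a_q(M)=\sum_\pi m_\pi a_q(\pi)$, and \eqref{eq:small} holds. So the $m_\pi$ are bounded in terms of $n$ and $\Pi$. This bounds the rank of $M$, which is at least $\frac12(d-1)^{n-1}$, hence it bounds $d$. \qed

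\end{document}
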